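\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools,bbm,a4wide,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\ind}{\mathbbm{1}}
\newcommand{\FT}[1]{\widehat{#1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\con}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
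\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Breakdown of the Boltzmann--Nordheim approximation\\
for weakly interacting lattice fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider fermions on a $d$-dimensional lattice with a finite range
interaction of strength $\lambda$, started in a translation invariant quasi-free
state with a smooth momentum distribution. Kinetic theory predicts that this
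distribution changes only on the time scale $\lambda^{-2}$. We prove that the
prediction is false in general. To the initial data we attach an explicit growth
rate $\gamma\ge0$. If $\gamma>0$, the exact many-body evolution changes the
distribution and its entropy by an amount of order one at time
$(\frac{d}{2\gamma}+o(1))\lambda^{-1}\ln\lambda^{-1}$, uniformly in the lattice
size, and this time is sharp. For spinless fermions with nearest neighbour
hopping, every nonzero potential has an open set of such data. For the Hubbard
model at half filling, all data carrying a current have $\gamma>0$. In these
cases the error from truncating the cumulant hierarchy does not vanish as
$\lambda\to0$, and the kinetic limit does not hold uniformly on any interval
$[0,T_*]$ of kinetic times.
\end{abstract}

\tableofcontents

\section{Introduction}

The kinetic limit of weakly nonlinear waves is now a theorem in one central
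case. For the cubic Schr\"odinger equation on a large continuum torus, Deng and
Hani \cite{DH1,DH2} proved that the covariance of the field follows the wave
kinetic equation, uniformly over times $0\le t\le T_*\lambda^{-2}$, where
$\lambda$ is the coupling. The corresponding statement for a weakly interacting
Fermi gas, with the Boltzmann--Nordheim equation as the limit, is an old
conjecture. It is supported by perturbation theory \cite{Hug,HL,BCEP,LS09}, and
Erd\H{o}s, Salmhofer and Yau \cite{ESY} derive the equation from the hypothesis
that the state stays approximately quasi-free. For the Hubbard model the
predicted equation is derived and studied in \cite{FLMS,LMS}. In thermal
equilibrium, kinetic damping of time correlations was proved for the discrete
nonlinear Schr\"odinger equation (DNLS) by Lukkarinen and Spohn \cite{LS11}, and
recently for lattice fermions by Madsen, Nam, Spohn and Tran \cite{MNST}.

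Lukkarinen, Pirnes and Vuoksenmaa \cite{LPV} have proposed a route to the
nonequilibrium conjecture. They truncate the cumulant hierarchy and show that
the resulting finite lattice kinetic equation is well-posed up to kinetic times,
for nearest neighbour hopping and general potentials and initial data. The
truncation error for quantum particles is written out in \cite{LP}. What remains
is to decide whether this error is small.

We show that for fermions it need not be. In the model of \cite{LPV}, for every
nonzero potential of finite range, there is an open set of smooth quasi-free
initial data for which the error is of order one at a time of order
$\lambda^{-1}\ln\lambda^{-1}$, far below the kinetic time. The data do not
depend on $\lambda$, and no perturbation is added to them. The simplest example
is the nearest neighbour repulsion with momentum distribution
$\frac12-f\sin(2\pi k_1)$, for any $0<|f|<\frac12$. More generally, for several
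species and any finite range hopping, we determine exactly which data stay
unchanged on the time scale $\lambda^{-1}\ln\lambda^{-1}$, and for how long the
others do. For the Hubbard model unstable data exist for every hopping, and for
nearest neighbour hopping at half filling they are open and dense.

The mechanism is the following. A pair of excitations whose total momentum is
within $O(\lambda)$ of certain special values has a kinetic energy band of width
$O(\lambda)$. For such pairs the interaction is not a small perturbation, and
out of equilibrium it can produce modes that grow like $\rme^{\gamma\lambda t}$.
These modes occupy a fraction $\lambda^d$ of momentum space, so the fluctuations
of the initial state give them an amplitude $\lambda^{d/2}$. The amplitude
becomes of order one when $\gamma\lambda t=\frac d2\ln\lambda^{-1}$.

Instabilities of this type are well known for linearized mean field equations.
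They go back to Penrose \cite{Pen}, and they include the instability of spin
currents found by Castaing \cite{Cas} and the fast flavour instability of
neutrinos. Our criterion for the Hubbard model is the lattice form of the
crossing criterion of Morinaga \cite{Mor}. The flat pair band of a bipartite
lattice is the one behind the $\eta$-pairing of Yang \cite{Yang}. The passage
from linear to nonlinear instability was made for the Vlasov equation in
\cite{GS}, and for classical particles with mean field scaling in \cite{HKN}.
Our task is to make this passage for a quantum system with short range forces,
uniformly in the volume. The main obstacle is that ordinary collisions perturb
the field much more than the size $\lambda^{d/2}$ of the growing modes.

\subsection{The microscopic systems and their kinetic theory}

Let $d\ge1$, $\Lambda=(\Z/L\Z)^d$, $\T^d=(\R/\Z)^d$ and
$\Lambda^*=L^{-1}\Lambda\subset\T^d$. As in \cite{LPV}, we write
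$\FT f(k)=\sum_x\rme^{-2\pi\ci k\cdot x}f(x)$ and
$\int_{\Lambda^*}\rmd k=|\Lambda|^{-1}\sum_{k\in\Lambda^*}$. There are $m\ge1$
species of fermions, with annihilation operators $a_s(x)$ and occupation numbers
$n_s(x)=a_s^*(x)a_s(x)$. The Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{s,x,y}\alpha(x-y)a_s^*(x)a_s(y)
+\frac\lambda2\sum_{s,s',x,y}V_{ss'}(x-y)
\bigl(n_s(x)-\tfrac12\bigr)\bigl(n_{s'}(y)-\tfrac12\bigr).
\end{equation}
The functions $\alpha$ and $V_{ss'}=V_{s's}$ on $\Z^d$ are real, even and
finitely supported, with $\alpha(0)=V_{ss}(0)=0$. We assume that $\supp\alpha$
generates $\Z^d$. Changing $\alpha(0)$, or omitting the terms $\frac12$, adds
conserved particle numbers to $H$ and does not affect the momentum
distributions below. The dispersion relation is $\omega=\FT\alpha$.

The hopping is \emph{bipartite} if there is $K_\pi\in\T^d$ with
$\rme^{2\pi\ci K_\pi\cdot x}=-1$ on $\supp\alpha$. Then $K_\pi$ is unique,
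$2K_\pi=0$, and $\omega(k+K_\pi)=-\omega(k)$. Nearest neighbour hopping,
$\omega(k)=-\sum_i\cos(2\pi k_i)$, is bipartite with
$K_\pi=(\frac12,\dots,\frac12)$. With $m=1$ it gives the fermionic model of
\cite{LPV}. The \emph{Hubbard model} has $m=2$, $V_{11}=V_{22}=0$ and
$V_{12}(x)=U\ind(x=0)$, $U\ne0$.

\emph{Initial data} will always mean smooth functions $W_s:\T^d\to(0,1)$,
$s=1,\dots,m$, independent of $\lambda$ and $L$. The initial state $\E^L$ is the
quasi-free state in which the modes $(s,k)$, $k\in\Lambda^*$, are occupied
independently with probabilities $W_s(k)$. The momentum distribution at the
microscopic time $t$ is
\[
W^{\lambda,L}_{t,s}(k)=|\Lambda|^{-1}
\E^L\bigl[\rme^{\ci tH}\FT a_s(k)^*\FT a_s(k)\rme^{-\ci tH}\bigr].
\]

For $m=1$, the finite lattice kinetic equation of \cite{LPV} is
\begin{align}\label{eq:kin}
W^{\rm kin}_T(k_0)=W(k_0)&+\int_0^T\!\rmd T'\!\int_{(\Lambda^*)^2}\!\rmd k_1\rmd k_2\,
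\frac{\sin(\lambda^{-2}T_0\,\Delta\omega)}{\Delta\omega}
\bigl(\FT V(k_1-k_2)-\FT V(k_1-k_3)\bigr)^2\nonumber\\
&\times\bigl((1-w_0)(1-w_1)w_2w_3-w_0w_1(1-w_2)(1-w_3)\bigr).
\end{align}
Here $k_3=k_0+k_1-k_2$,
$\Delta\omega=\omega(k_0)+\omega(k_1)-\omega(k_2)-\omega(k_3)$,
$w_j=W^{\rm kin}_{T'}(k_j)$, and $T_0$ is either $T-T'$ or a positive constant.
For nearest neighbour hopping and $d\ge3$, \cite[Theorem 2.1]{LPV} provides
$T_*>0$ and a solution on $[0,T_*]$ which is bounded uniformly in $\lambda$ and
$L$, once $L$ exceeds a suitable power of $\lambda^{-1}$. The formal limit of
\eqref{eq:kin} is the Boltzmann--Nordheim equation. If $W^{\rm BN}_T$ is its
solution, the kinetic conjecture, in the uniform form known for waves, asserts
that for some $T_*>0$ and all smooth $\varphi$
\begin{equation}\label{eq:conj}
\lim_{\lambda\to0}\,\limsup_{L\to\infty}\,\sup_{0\le T\le T_*}
\Bigl|\int_{\Lambda^*}\rmd k\,\varphi\,W^{\lambda,L}_{T\lambda^{-2}}
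-\int_{\T^d}\rmd k\,\varphi\,W^{\rm BN}_T\Bigr|=0 .
\end{equation}

\section{Main results}\label{sec:results}

There are two main results. Theorem \ref{thm:main} describes the exact evolution
in terms of a growth rate $\gamma$, and Theorem \ref{thm:data} shows that
$\gamma>0$ for large classes of data. The rate is read off from operators on
$L^2(\T^d)$. Denote convolution by $*$, and let
\[
\Sigma_s(k)=\sum_{s'}\FT V_{ss'}(0)\int_{\T^d}\bigl(W_{s'}-\tfrac12\bigr)
-(\FT V_{ss}*W_s)(k)
\]
be the Hartree--Fock correction to the dispersion relation.

\begin{definition}\label{def:gamma}\textup{(Growth rate)}
For $\xi\in\R^d$ and species $s,s'$, define the particle--hole operator
\[
A^{\rm ph}_{ss'}(\xi)\phi=(\xi\cdot\nabla\omega+\Sigma_s-\Sigma_{s'})\phi
+(W_s-W_{s'})\,(\FT V_{ss'}*\phi).
\]
If the hopping is bipartite, write $f^\pi(k)=f(K_\pi-k)$ and define also the pair
operator
\[
A^{\rm pp}_{ss'}(\xi)\phi=(\xi\cdot\nabla\omega+\Sigma_s+\Sigma^\pi_{s'})\phi
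+(1-W_s-W^\pi_{s'})\,(\FT V_{ss'}*\phi),
\]
restricted to $\phi^\pi=-\phi$ when $s=s'$. The growth rate $\gamma$ is the
supremum of $\im z$ over the spectra of all these operators.
\end{definition}

Each operator is a real multiplication operator plus a real operator of finite
rank which does not depend on $\xi$. Its nonreal spectrum therefore consists of
isolated eigenvalues in conjugate pairs, and $0\le\gamma<\infty$. We denote the
kinetic entropy by
\[
S_L[W]=-\sum_s\int_{\Lambda^*}\rmd k\,\bigl(W_s\ln W_s+(1-W_s)\ln(1-W_s)\bigr).
\]

\begin{theorem}\label{thm:main}\textup{(Breakdown time)}
Take $d,m\ge1$, a Hamiltonian \eqref{eq:H}, and initial data $W$ with growth
rate $\gamma$.
\begin{enumerate}[(a)]
\item Suppose $\gamma>0$. There are $c,\lambda_0>0$ and times $t_\lambda$ with
\[
\lim_{\lambda\to0}\frac{\lambda t_\lambda}{\ln\lambda^{-1}}=\frac{d}{2\gamma},
\]
such that for all $0<\lambda<\lambda_0$ and all $L\ge\lambda^{-2}$
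\begin{equation}\label{eq:main}
\sum_s\int_{\Lambda^*}\rmd k\,\ln\frac{1-W_s}{W_s}\,
\bigl(W^{\lambda,L}_{t_\lambda,s}-W_s\bigr)
\ \ge\ S_L[W^{\lambda,L}_{t_\lambda}]-S_L[W]\ \ge\ c .
\end{equation}
\item Take $M>0$ with $2\gamma M<d$. There is $\beta>0$ such that for every
smooth $\varphi$, every $s$, all small $\lambda$ and all $L\ge\lambda^{-2}$
\[
\sup_{0\le t\le M\lambda^{-1}\ln\lambda^{-1}}
\Bigl|\int_{\Lambda^*}\rmd k\,\varphi\,\bigl(W^{\lambda,L}_{t,s}-W_s\bigr)\Bigr|
\le C_{\varphi,M}\lambda^\beta .
\]
\end{enumerate}
\end{theorem}

The entropy difference in \eqref{eq:main} is the relative entropy per site of
the true state with respect to the quasi-free state with the same covariance.
Thus the closure assumption itself fails at time $t_\lambda$.

\begin{theorem}\label{thm:data}\textup{(Unstable data)}
The set of initial data with $\gamma>0$ is open in the supremum norm.
\begin{enumerate}[(a)]
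\item Let $m=1$ and let the hopping be bipartite. Then this set is nonempty for
every $V\ne0$. For nearest neighbour hopping in $d\ge2$, $V(x)=v\ind(|x|=1)$ and
$W(k)=\frac12-f\sin(2\pi k_1)$ with $|f|<\frac12$, one has
$\gamma\ge|vf|/\sqrt3$.
\item Consider the Hubbard model with any hopping. Say that $F:\T^d\to\R$ has a
crossing if, for some $e\in\R^d$, the image of the measure $F(k)\rmd k$ under
$k\mapsto e\cdot\nabla\omega(k)$ takes both signs. Then $\gamma>0$ if and only
if $W_1-W_2$ has a crossing, or the hopping is bipartite and $1-W_1-W_2^\pi$ has
a crossing. In particular, $\gamma>0$ if
\[
\int(W_1-W_2)=0\quad\text{and}\quad\int\nabla\omega\,(W_1-W_2)\ne0 ,
\]
and, for bipartite hopping, also if
\[
\int(W_1+W_2)=1\quad\text{and}\quad\int\nabla\omega\,(W_1+W_2)\ne0 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:error}\textup{(Truncation error)}
Suppose $\gamma>0$. Then \eqref{eq:conj} fails for every $T_*>0$ and for every
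trajectory $W^{\rm BN}_T$ which is weakly continuous at $T=0$. Suppose in
addition that $m=1$, $d\ge3$, the hopping is nearest neighbour, and
$W^{\rm kin}$ solves \eqref{eq:kin} on $[0,T_*]$ with a bound independent of
$\lambda$ and $L$. Then there is $c>0$ such that, for small $\lambda$ and
$L\ge\lambda^{-2}$,
\[
\sup_{0\le T\le T_*}\int_{\Lambda^*}\rmd k\,
\bigl|W^{\lambda,L}_{T\lambda^{-2}}-W^{\rm kin}_T\bigr|\ge c .
\]
\end{corollary}

\begin{remark}
We do not follow the system beyond $t_\lambda$. In particular, we do not
identify the limit at a fixed kinetic time $T>0$. Agreement with kinetic theory
at such times would require the system to undo the entropy increase in
\eqref{eq:main}. We do not expect this, but we have not excluded it. Nor do we
prove \eqref{eq:conj} when $\gamma=0$.
\end{remark}

\begin{remark}
For $m=1$ only the pair operator can have nonreal spectrum. If $F=1-W-W^\pi$ has
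a strict sign, this operator is self-adjoint in $L^2(|F|^{-1}\rmd k)$. For a
Fermi--Dirac distribution $F$ has a strict sign or vanishes identically. Hence
$\gamma=0$, and there is no conflict with \cite{MNST}. For the one-component
bosons and DNLS of \cite{LPV} the analogous factors are $1+W+W^\pi$ and
$W+W^\pi$, which are positive. Among the three models of \cite{LPV}, this
obstruction therefore concerns only the fermions.
\end{remark}

\subsection{Norms and spaces of Wick polynomials}\label{sec:norms}

Until Section \ref{sec:proofs} we work on $\Z^d$. Let $\fA$ be the CAR algebra,
with norm $\norm{\cdot}_{\rm op}$, and let $\E$ be the gauge invariant quasi-free
state with distribution $W$. The Hamiltonian generates a group of automorphisms
of $\fA$. We refer to \cite{BR} for these objects.

We use labels $\mu=(s,\sigma)$ and $\nu=(s',\sigma')$ with $\sigma,\sigma'=\pm$,
and set $\bar\mu=(s,-\sigma)$, $\psi_{s,+}=a_s$, $\psi_{s,-}=a_s^*$. Then
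\[
\E[\FT\psi_{\bar\nu}(k')\FT\psi_\nu(k)]=\delta(k+k')W_\nu(k),\qquad
W_{s,+}(k)=W_s(k),\quad W_{s,-}(k)=1-W_s(-k).
\]
A pair $b=(\nu,k)$ is called a \emph{leg}, and $\int\rmd b$ includes the sum over
$\nu$. Let $\fF$ be the completion of $\fA$ in the norm
$\norm{X}=\E[X^*X]^{1/2}$. It is a Fock space. Its subspace of \emph{degree} $n$
consists of the Wick polynomials
\[
\int\rmd b_1\cdots\rmd b_n\,f(b_1,\dots,b_n)\,
\wick{\FT\psi(b_1)\cdots\FT\psi(b_n)},\qquad
\norm f^2=n!\int|f|^2\prod_{i}W(b_i),
\]
with antisymmetric kernels $f$. We identify polynomials with their kernels, and
use the same norm for kernels that are not antisymmetric. For bounded degree it
is equivalent to the $L^2$ norm. Projections onto degrees are denoted by $P_n$,
$P_{\le n}$ and $P_{>n}$. The translate of $f$ by $x$ is
$f(x)=\rme^{2\pi\ci x\cdot\bk}f$, where $\bk=k_1+\dots+k_n$.

Let $|f|_\infty$ be the supremum norm of the kernels. To define $|f|_j$, fix at
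most $j$ legs, take the $L^2$ norm in the others, and take the supremum over the
choice and the values of the fixed legs. By Wick's theorem, the kernels of a
product $fg$ are antisymmetrized sums of terms in which some legs of $f$ are
integrated against legs of $g$ with bounded weights. The Cauchy--Schwarz
inequality gives, for bounded degrees,
\begin{equation}\label{eq:alg}
\norm{fg}\lesssim\norm f\norm g,\qquad
|fg|_j\lesssim\sum_{j_1+j_2=j}|f|_{j_1}|g|_{j_2},\qquad
|fg|_\infty\lesssim|f|_\infty|g|_\infty .
\end{equation}
A \emph{field} is a family $r=(r_\mu)_\mu$ of odd elements of $\fF$. Its kernels
are written $r(\mu;b_1,\dots,b_n)$. We write $\psi$ for the field
$(\psi_\mu(0))_\mu$.

Put $\ell=\ln\lambda^{-1}$. The notation $X\lesssim Y$ means $X\le CY$, and
$X\prec Y$ means $X\le C\ell^CY$. Constants may depend on the model, on $W$, on
bounds for the degrees, and on the parameters $M,\eta,\eta',a$ appearing in the
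text. They never depend on $\lambda$ or on the amplitude $\delta$ of Section
\ref{sec:growth}. All statements are for $\lambda$ small, depending on all other
parameters.

\subsection{Structure and key ideas of the proofs}

We use the time variable $\tau=\lambda t$ and treat the Heisenberg equation as a
nonlinear equation for a field. In Section \ref{sec:linear} we linearize it
around the Hartree--Fock solution. In each degree, the main part of the
linearized operator is a sum of two-body operators, one for each leg. A
factorization of Faddeev type shows that the growth rate is at most $\gamma$ in
every degree.

In Section \ref{sec:growth} we remove the two-body terms near the flat bands and
solve the remaining equation to high accuracy. This reference solution contains
the ordinary collisions. Its kernels are bounded up to logarithms, so the
removed terms are as small as their supports, namely of size nearly
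$\lambda^{d/2}$. They are the seed of the instability, and we bound their growth
from both sides.

In Section \ref{sec:exact} we solve the equation truncated at a large fixed
degree, and compare it with the exact evolution. As in the method of Grenier
\cite{Gre}, this needs a stability estimate whose rate does not depend on the
order of the approximation. That estimate is Lemma \ref{lem:product}. Its only
input about the exact field is the bound $\norm{a_s(x,t)}_{\rm op}\le1$. In
Section \ref{sec:proofs} we deduce that the state has correlations of order one
at large distances, and conservation of entropy then forces $W$ to change.

\section{Preliminaries}

Set $\Sigma_\mu(k)=\sigma\Sigma_s(\sigma k)$ and
$\omega_\mu=\sigma\omega+\lambda\Sigma_\mu$. These are trigonometric polynomials
of bounded degree, and $\omega_{\bar\mu}(-k)=-\omega_\mu(k)$. The \emph{flat
point} of the pair $(\mu,\nu)$ is $0$ if $\sigma=\sigma'$, and it is $K_\pi$ if
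$\sigma\ne\sigma'$ and the hopping is bipartite. Let $\cK\subset\{0,K_\pi\}$ be
the set of all flat points. Define
\begin{equation}\label{eq:OmK}
\Omega_K(\mu,\nu,k)=\lambda^{-1}\bigl(\omega_\mu(K+k)-\omega_\nu(k)\bigr).
\end{equation}

\begin{lemma}\label{lem:sublevel}
There is $p\in(0,\frac14]$ such that, for all $K\in\T^d$ and all nonreal $z$,
with $y=\min(1,|\im z|)$,
\begin{align}
\int\rmd k\,\rmd k'\,
\bigl|\lambda^{-1}\bigl(\omega_\mu(K+k+k')-\omega_\nu(k)-\omega_{\nu'}(k')\bigr)-z\bigr|^{-2}
&\lesssim y^{-2}\lambda^{4p},\label{eq:three}\\
\int\rmd k\,|\Omega_K(\mu,\nu,k)-z|^{-2}&\lesssim y^{-2}(\lambda/\Delta)^{4p}.
\label{eq:two}
\end{align}
Here $\Delta$ is the distance from $K$ to the flat point of $(\mu,\nu)$, and
$\Delta=1$ if there is none.
\end{lemma}

\begin{proof}
If a trigonometric polynomial $\Phi$ of bounded degree has a coefficient of
modulus at least $\Delta$, then the set $\{|\Phi|\le u\}$ has measure
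$\lesssim(u/\Delta)^\vartheta$, with $\vartheta>0$ depending only on the degree
and the number of variables. In one variable this follows by splitting the
polynomial into linear factors. The general case follows by induction, treating
separately the set on which the relevant coefficient in the first variable is
smaller than $\sqrt{u\Delta}$. Suppose $\Phi$ is real and the coefficient is not
the constant one. Applying the bound to $\Phi-\lambda\re z$ with
$u=\sqrt{\lambda\Delta}$ gives
\[
\int|\lambda^{-1}\Phi-z|^{-2}\lesssim y^{-2}(\lambda/\Delta)^{\vartheta/2}+\lambda/\Delta .
\]

In \eqref{eq:three}, the coefficient with index $(x,x)$, $x\in\supp\alpha$, has
modulus $|\alpha(x)|+O(\lambda)$. In \eqref{eq:two}, the coefficient with index
$x$ has modulus $|\alpha(x)||\rme^{2\pi\ci K\cdot x}-\sigma\sigma'|+O(\lambda)$.
Since $\supp\alpha$ generates $\Z^d$, the largest of these is $\gtrsim\Delta$,
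unless $\Delta\lesssim\lambda$. In the latter case \eqref{eq:two} is trivial.
\end{proof}

The next lemma is a quantitative form of the Gearhart--Pr\"uss argument.

\begin{lemma}\label{lem:GP}
Let $B_0,B_1,X$ be bounded Hilbert space operators, with $B_0$ self-adjoint and
$\norm{B_1},\norm X\le C_0$. Let $y>0$, and suppose that the spectrum of
$B=B_0+B_1$ lies in $\{\im z<y\}$ and that $\norm{(B-z)^{-1}X}\le\vartheta$ for
$\im z=y$. If $\ci v'=Bv+Xf$ and $v(0)=0$, then
\[
\norm{v(\tau)}^2\le2C_0(\vartheta+\vartheta^2)
\int_0^\tau\rmd\tau'\,\rme^{2y(\tau-\tau')}\norm{f(\tau')}^2 .
\]
If $\norm{(B-z)^{-1}}\le C_1$ for $\im z=y$, then
$\norm{\rme^{-\ci\tau B}}\le C\rme^{y\tau}$ for $\tau\ge0$, where $C$ depends
only on $C_0,C_1,y$.
\end{lemma}

\begin{proof}
Set $f=0$ after time $\tau$, and multiply $v(\tau')$ and $f(\tau')$ by
$\rme^{-y\tau'}$ to obtain $\tilde v$ and $\tilde f$. Plancherel's theorem in
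time gives $\norm{\tilde v}_{L^2}\le\vartheta\norm{\tilde f}_{L^2}$. The first
claim follows by integrating
$(\norm{\tilde v}^2)'\le2C_0(\norm{\tilde v}^2+\norm{\tilde v}\norm{\tilde f})$.
For the second, apply the first to
$v=(\rme^{-\ci\tau B}-\rme^{-\ci\tau B_0})v_0$ with $X=B_1$.
\end{proof}

In the following lemma it is essential that $C_*$ does not depend on the degree.
The interpolation in the proof is of the kind used in Yudovich's uniqueness
theorem for the Euler equation.

\begin{lemma}\label{lem:product}
There is $C_*$, depending only on $W$, with the following property. For
$i=1,2,3$, let $X_i\in\fA$ satisfy $\norm{X_i}_{\rm op}\le1$, and let
$u_i=\psi_{\mu_i}(x_i)+r_i$, where $r_i$ has degree at most $D$ and
$\norm{r_i}\le\rho\le1$. Then for every $N$
\[
\norm{X_1X_2X_3-u_1u_2u_3}\le C_*\max_i\norm{X_i-u_i}+C_{D,N}\,\rho^N .
\]
The same bound holds for products of two factors.
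\end{lemma}

\begin{proof}
By \eqref{eq:alg} and density, we may assume that each $r_i$ is a polynomial in
finitely many $\psi_\mu(x)$. By Wick's theorem, left or right multiplication by
$\psi_\mu(x)$ is, up to the sign $(-1)^n$, the sum of a creation and an
annihilation operator on $\fF$. It is bounded by a constant depending only on
$\inf W_\nu$. Hence right multiplication by $u_i$ is bounded. It commutes with
left multiplication by $\fA$, and so does its adjoint.

Consider multiplication of a kernel of degree $n$ by one of degree $n'\le D$.
There are $O(n^l)$ ways to contract $l$ legs, and the ratio of the normalizations
is $O(n^{n'/2-l})$. The weights of the remaining legs of the first kernel are
unchanged. Thus left and right multiplication by $r_i$, and their adjoints, have
norm at most $C_Dn^{D/2}\rho$ on degrees up to $n\ge1$. Choose
$j=\lfloor c_D\rho^{-2/D}\rfloor$ with $c_D$ small. On degrees up to $(4j+2)D$,
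the multiplications by $u_i$ and their adjoints are then bounded by some
$C_1\ge1$ depending only on $W$. If $j=0$, then $\rho$ is bounded below and the
claim is trivial. Assume $j\ge1$, and write
\[
X_1X_2X_3-u_1u_2u_3=(X_1-u_1)u_2u_3+X_1(X_2-u_2)u_3+X_1X_2(X_3-u_3).
\]
The factors $X_i$ on the left are contractions on $\fF$. It remains to bound
$B\zeta$, where $\zeta=X_i-u_i$ and $B$ is right multiplication by $u_3$ or
$u_2u_3$. By the commutation property,
$(B^*B)^j\zeta=(X_i-u_i)\,(B^*B)^j1$, which has norm at most
$(1+C_1)C_1^{4j}$. H\"older's inequality for the spectral measure of $B^*B$ gives
\[
\norm{B\zeta}\le\norm\zeta^{1-\frac1{2j}}\norm{(B^*B)^j\zeta}^{\frac1{2j}}
\le2C_1^3\norm\zeta^{1-\frac1{2j}}
\le2\rme C_1^3\max(\norm\zeta,\rme^{-2j}).
\]
Finally, $\rme^{-2j}\le C_{D,N}\rho^N$.
\end{proof}

\section{The linearized evolution}\label{sec:linear}

\subsection{Rewriting the Heisenberg equation}

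Let $[X_1,X_2,X_3]=\frac16\sum_\pi\operatorname{sgn}(\pi)X_{\pi(1)}X_{\pi(2)}X_{\pi(3)}$
be the antisymmetrized product. For a field $u$ put
\[
\cN(u)_\mu=\sigma\sum_{s',y}V_{ss'}(y)\,[u_{s',-}(y),u_{s',+}(y),u_\mu].
\]
By the anticommutation relations, the evolved operators $u_\mu=\psi_\mu(0,t)$
satisfy $\ci\partial_tu_\mu=\sigma\omega(\bk)u_\mu+\lambda\cN(u)_\mu$. Let
$\mathbf E$ be multiplication of kernels by $\sum_i\omega_{\nu_i}(k_i)$. The
unitaries $\rme^{\ci t\mathbf E}$ implement automorphisms of $\fA$ which preserve
$\E$ and commute with translations. Define
\[
\Psi_\mu(\tau)=\rme^{\ci t\mathbf E}\psi_\mu(0,t),\qquad t=\tau/\lambda .
\]
Then $\norm{\Psi_\mu}_{\rm op}\le1$, and $\Psi$ has the same equal-time
correlations as the evolved operators. In Duhamel form, it satisfies
\begin{equation}\label{eq:Psi}
\ci\Psi'=\Omega\Psi+\cN(\Psi)-\Sigma(\bk)\Psi,\qquad\Psi(0)=\psi .
\end{equation}
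On the component $\mu$, the operators here are
$\Omega=\lambda^{-1}(\omega_\mu(\bk)-\mathbf E)$ and
$\Sigma(\bk)=\Sigma_\mu(\bk)$.

For $X_i$ of degree one, Wick's theorem gives
\begin{equation}\label{eq:wick3}
[X_1,X_2,X_3]=\wick{X_1X_2X_3}+\con{X_1,X_2}X_3+\con{X_2,X_3}X_1+\con{X_3,X_1}X_2,
\end{equation}
where $\con{X,Y}=\frac12\E[XY-YX]$. With $c_\nu=W_\nu-\frac12$ we have
$\con{\FT\psi_{\bar\nu}(k'),\FT\psi_\nu(k)}=\delta(k+k')c_\nu(k)$ and
$c_{\bar\nu}(-k)=-c_\nu(k)$. It follows that
$\cN(\psi)=\fs+\Sigma(\bk)\psi$, where $\fs$ has degree three and a smooth
kernel. Also $\Omega\psi=0$. Hence the equation \eqref{eq:Psi} for $\psi+r$ reads
\begin{equation}\label{eq:r}
\ci r'=\Omega r+\fs+\cL r+Q(r),\qquad\cL=\cL_++\cL_0+\cL_- .
\end{equation}
Here $Q$ collects the terms of $\cN(\psi+r)$ which are quadratic or cubic in $r$.
In the linear terms, the contraction of the two factors $\psi$ with each other
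cancels $\Sigma(\bk)r$. The operators $\cL_+$, $\cL_0$, $\cL_-$ are the terms in
which none, one, or both of these factors are contracted with $r$. Thus $\cL_+$
adds two legs, multiplies by bounded functions and antisymmetrizes, while $\cL_-$
integrates two legs against bounded functions. Nothing more about $\cL_\pm$ will
be used.

We need $\cL_0$ explicitly. Let $\fh$ be the $L^2$ space of functions of
$(\mu,\nu,k)$. For $K\in\T^d$ define on $\fh$
\begin{align*}
(J_Kf)(\mu,\nu,k)&=f(\bar\nu,\bar\mu,-k-K),\\
(\fb_Kf)(\mu,\nu,k)&=c_\nu(k)f(\mu,\nu,k)+c_\mu(k+K)(J_Kf)(\mu,\nu,k),\\
(\fa_K\Gamma)(\mu,\nu,k)&=\ind(\mu=\nu)\,\sigma\sum_{s''}\FT V_{ss''}(K)
\int\rmd k'\,\Gamma\bigl((s'',+),(s'',+),k'\bigr)\\
&\qquad-\sigma\sigma'\bigl(\FT V_{ss'}*\Gamma(\mu,\nu,\cdot)\bigr)(k).
\end{align*}
The operator $h_K=\fa_K\fb_K$ has finite rank and a bounded integral kernel,
smooth in $K$. Let $\fh_K^-=\{\Gamma:J_K\Gamma=-\Gamma\}$. Substitution in the
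definitions shows that
\begin{equation}\label{eq:ab}
\fb_K\fh\subset\fh_K^-,\quad\fa_K\fh^-_K\subset\fh^-_K,\quad
\fb_K\Omega_K=\Omega_K\fb_K,\quad
\fb_K=W_\nu(k)-W_\mu(k+K)\ \text{ on }\fh^-_K .
\end{equation}
All these operators preserve the three \emph{sectors} of $\fh$ given by the
value of $\sigma-\sigma'$.

On kernels of degree $n$, let $K_i=\sum_{j\ne i}k_j$, and let $h_i$ act as
$h_{K_i}$ in the variables $(\mu,b_i)$. We call the other legs the
\emph{spectators} of leg $i$.

\begin{lemma}\label{lem:L0}
In degree $n$ we have $\cL_0=\sum_{i=1}^nh_i$. Moreover, let
$\fs_{K,\mu,\nu,k}\in\fh$ be the kernel $\fs$ with its first two legs fixed to
$(\bar\nu,-k)$ and $(\mu,k+K)$. Then
\begin{equation}\label{eq:as}
\fa_K\Gamma=3\sum_{\mu,\nu}\int\rmd k\,\Gamma(\mu,\nu,k)\,\fs_{K,\mu,\nu,k},
\qquad\Gamma\in\fh_K^- .
\end{equation}
\end{lemma}

\begin{proof}
Consider the terms in which leg $i$ is contracted. The spectators form an even
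monomial which stays inside the Wick product. Moving leg $i$ to the front and
moving the new leg back to position $i$ produce the same sign. We may therefore
compute with the degree one expression
$r_\mu(x)=\sum_\nu\int\rmd k\,\rme^{2\pi\ci(k+K)\cdot x}f(\mu,\nu,k)\FT\psi_\nu(k)$,
where $K=K_i$. For it,
\begin{equation}\label{eq:Gamma}
\con{\psi_{\bar\nu}(y),r_\mu(x)}+\con{r_{\bar\nu}(y),\psi_\mu(x)}
=\int\rmd k\,\rme^{2\pi\ci((k+K)\cdot x-k\cdot y)}\,\Gamma(\mu,\nu,k),
\qquad\Gamma=\fb_Kf .
\end{equation}
Denote the right hand side by $\Gamma_{(\bar\nu,y),(\mu,x)}$. By
\eqref{eq:wick3}, the terms in question sum to
\begin{equation}\label{eq:cyc}
\sigma\sum_{s',y}V_{ss'}(x-y)\,(\Gamma_{12}\psi_3+\Gamma_{23}\psi_1+\Gamma_{31}\psi_2),
\end{equation}
with $1=((s',-),y)$, $2=((s',+),y)$ and $3=(\mu,x)$. The first term has as its
kernel the first term of $\fa_K\Gamma$. Since $\Gamma_{31}=-\Gamma_{13}$, the
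other two give the second term of $\fa_K\Gamma$, for $\sigma'=-$ and $\sigma'=+$
respectively.

The kernel of $\wick{\psi_1\psi_2\psi_3}$ is $\frac16$ times a determinant of
plane waves. The condition $\Gamma\in\fh^-_K$ says that $\Gamma$ is antisymmetric
in the legs $(\bar\nu,-k)$ and $(\mu,k+K)$. Integrating the determinant against
$\Gamma$ in these two legs gives twice the bracket in \eqref{eq:cyc}, which
proves \eqref{eq:as}.
\end{proof}

\subsection{The two-body operator}

Let $A_K=\Omega_K+h_K$. For fixed spectators, $\Omega+h_i$ equals $A_{K_i}$ plus
a real constant. Fix $\eta>0$, with $\eta\le\gamma/10$ if $\gamma>0$, and put
\[
\gamma_+=\gamma+\eta,\qquad\gamma_-=\max(\gamma-4\eta,\eta).
\]
In both cases $2\gamma_-\ge\gamma+2\eta$.

\begin{lemma}\label{lem:twobody}
The following bounds hold uniformly in $K$ and $\tau\ge0$.
\begin{enumerate}[(a)]
\item $\norm{(A_K-z)^{-1}}\lesssim1$ for $\im z\ge\gamma_+$, and
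$\norm{\rme^{-\ci\tau A_K}}\lesssim\rme^{\gamma_+\tau}$.
\item If $\gamma>0$, there are projections $\Pi_K$, measurable in $K$ and
commuting with $A_K$, such that
\[
\norm{\rme^{\ci\tau A_K}\Pi_K}\lesssim\rme^{-\gamma_-\tau},\qquad
\norm{\rme^{-\ci\tau A_K}(1-\Pi_K)}\lesssim\rme^{(\gamma-3\eta)\tau}.
\]
\item Let $\gamma>0$ and $0<\eta'\le\eta$. Let the kernel $Y$ of degree three
solve $\ci Y'=(\Omega+h_3)Y+\fs$ with $Y(0)=0$. There is $C$ such that
\[
\norm{\ind(\dist(K_3,\cK)\le C\lambda)\,Y(\tau)}
\gtrsim\lambda^{d/2}\rme^{(\gamma-\eta')\tau}\qquad\text{for }\tau\ge C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We work in one sector, with $\Delta$ as in Lemma \ref{lem:sublevel}. The operator
$h_K$ is bounded from $L^2$ to $L^\infty$. By \eqref{eq:two} there is $R$ such
that $\norm{(\Omega_K-z)^{-1}h_K}\le\frac12$ whenever $\Delta\ge R\lambda$ and
$\im z\ge\eta$. For such $K$, claims (a) and (b) follow from a Neumann series and
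Lemma \ref{lem:GP}, with $\Pi_K=0$.

Otherwise $K=K_0+\lambda\xi$, where $K_0$ is the flat point of the sector and
$|\xi|\le R$. By Taylor's formula, uniformly for bounded $\xi$,
\[
A_K=A^0(\xi)+O(\lambda),\qquad A^0(\xi)=\Omega^0+h_{K_0},
\]
where $\Omega^0=\sigma\xi\cdot\nabla\omega(k+K_0)+\Sigma_\mu(k+K_0)-\Sigma_\nu(k)$.
We drop the index $K_0$. For nonreal $z$, the operator $\Omega^0+\fa\fb-z$ is
invertible if and only if $1+\fb(\Omega^0-z)^{-1}\fa$ is invertible on $\fh^-$.
By \eqref{eq:ab}, this holds if and only if $\Omega^0+\fb\fa-z$ is invertible on
$\fh^-$. In $\fb\fa$ the first term of $\fa$ drops out, because $\mu=\nu$ forces
$K_0=0$. So on each component $(\mu,\nu)$ we obtain
\[
\phi\mapsto\Omega^0\phi+\sigma\sigma'\bigl(W_\mu(k+K_0)-W_\nu(k)\bigr)\,\FT V_{ss'}*\phi .
\]
For $(\sigma,\sigma')=(+,+)$ this is $A^{\rm ph}_{ss'}(\xi)$, and on $\fh^-$ the
components $(-,-)$ are determined by these. For $(+,-)$ it is
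$A^{\rm pp}_{ss'}(\xi)$ in the variable $k+K_\pi$. In that case membership in
$\fh^-$ ties the component $(s',s)$ to $(s,s')$ if $s\ne s'$, and means
$\phi^\pi=-\phi$ if $s=s'$. The substitution
$(\mu,\nu,k)\to(\bar\mu,\bar\nu,-k)$ turns the sector $(-,+)$ into
$-A^{\rm pp}_{ss'}(-\xi)$. Therefore $\gamma$ is the supremum of $\im z$ over the
spectra of the operators $A^0(\xi)$.

Claim (a) now follows from compactness of $\{|\xi|\le R\}$ and Lemma
\ref{lem:GP}. For (b), note that for each $\xi$ some line $\im z=y$ with
$\gamma-4\eta<y<\gamma-3\eta$ misses the spectrum of $A^0(\xi)$. The two parts of
the spectrum can be enclosed in fixed contours on either side of this line, for
all nearby $\xi$ and all small $\lambda$. Cover $\{|\xi|\le R\}$ by finitely many
such neighbourhoods, and let $\Pi_K$ be the Riesz projection of the upper
contour. The contour integrals for the exponentials give (b).

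For (c), choose a sector, $\xi_0$, and an eigenvalue $z_0$ of $A^0(\xi_0)$ with
$\im z_0>\gamma-\eta'$. Take a circle in $\{\im z>\gamma-\eta'\}$ which isolates
$z_0$, and let $\Pi^0$ be its Riesz projection. We claim that $\Pi^0h\ne0$.
Otherwise $\Pi^0\Omega^0=A^0\Pi^0$, so that
$\Pi^0(\Omega^0-z_0)^n=(A^0-z_0)^n\Pi^0=0$ for large $n$. This is impossible,
since $\Omega^0-z_0$ is invertible. By \eqref{eq:as}, we then have
$\Pi^0\fs_{K_0,\mu,\nu,k}\ne0$ for some $(\mu,\nu,k)$ in the sector.

Let $\Pi'$ be the Riesz projection of $A_K$, $K=K_0+\lambda\xi$, for the same
sector and circle. By continuity, $\norm{\Pi'\fs_{K,\mu,\nu,k}}\gtrsim1$ for
$(\xi,k)$ in a fixed bounded open set. This is a set of spectators of measure
$\gtrsim\lambda^d$. For these spectators $\Omega+h_3$ equals
$B=A_K-\Omega_K(\mu,\nu,k)$, where the subtracted number is real and bounded. On
the range of $\Pi'$, both $B$ and $B^{-1}$ are uniformly bounded, and
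$\norm{\rme^{\ci\tau B}}\lesssim\rme^{-(\gamma-\eta')\tau}$. Since
\[
\Pi'Y(\tau)=(\rme^{-\ci\tau B}-1)B^{-1}\Pi'\fs_{K,\mu,\nu,k},
\]
claim (c) follows by integration over the spectators.
\end{proof}

\subsection{Resolvent bounds in all degrees}

\begin{lemma}\label{lem:many}
Let $P$ be the projection onto a bounded interval of degrees, and let
$B=P(\Omega+\cL)P$, acting on the fields in the range of $P$. For
$\im z\ge\gamma_+$ and $\tau\ge0$,
\[
\norm{(B-z)^{-1}}\lesssim1,\qquad
\norm{(B-z)^{-1}P\cL_+}\lesssim\lambda^{2p},\qquad
\norm{\rme^{-\ci\tau B}}\lesssim\rme^{\gamma_+\tau}.
\]
\end{lemma}

\begin{proof}
Let $R_0=(\Omega-z)^{-1}$. Applying \eqref{eq:three} to the two legs which are
added or integrated, we get
\[
\norm{R_0\cL_+}+\norm{\cL_-R_0}\lesssim\lambda^{2p}.
\]
Next let $i\ne j$, and fix all legs other than $i$ and $j$. Suppressing sums over
labels, we have $|h_jf|(k_i,k_j)\lesssim\norm{f(k_i,\cdot)}_{L^2}$, and hence
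$|h_iR_0h_jf|(k_i,k_j)\lesssim\norm{R_0(\cdot,k_j)}_{L^2}\norm f_{L^2}$. By
\eqref{eq:three}, $\norm{h_iR_0h_j}\lesssim\lambda^{2p}$. On all kernels of
degree $n$ it follows that
\[
1+R_0\sum_ih_i=\prod_{i}(1+R_0h_i)+O(\lambda^{2p}).
\]
The factor $1+R_0h_i$ has the inverse $1-(\Omega+h_i-z)^{-1}h_i$, which is
uniformly bounded by Lemma \ref{lem:twobody}(a). So $\Omega+\cL_0-z$ has a
uniformly bounded inverse. This inverse commutes with permutations of the legs
and thus preserves antisymmetry. With $\cL_\pm$ compressed by $P$, we finally
have
\[
B-z=(1+\cL_-R_0)(\Omega+\cL_0-z)(1+R_0\cL_+)+O(\lambda^{2p}).
\]
This proves the first bound. The second follows from
$(B-z)^{-1}=(1-(B-z)^{-1}P\cL)R_0$, and the third from Lemma \ref{lem:GP}.
\end{proof}

\section{Growth of the fluctuations}\label{sec:growth}

If $\gamma>0$, put $\tau_*=d\ell/\gamma$. If $\gamma=0$, put $\tau_*=(M+1)\ell$,
with $M$ as in Theorem \ref{thm:main}(b). Fix $\eta$ as before and then $a>0$,
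both independent of $\lambda$ and so small that
\begin{equation}\label{eq:param}
\rme^{\eta\tau_*}\le\lambda^{-p/20},\qquad\lambda^{-ad}\le\rme^{\eta\tau_*/8}.
\end{equation}
Set
\[
q=\lambda^{1-a},\qquad\eps=\lambda^{d/2-ad}.
\]
Then $q^{d/2}\le\lambda^p$, and $X\prec q^{d/2}$ implies $X\lesssim\eps$. In
degrees $n\ge3$ let $\chi_i=\ind(\dist(K_i,\cK)\le q)$, and in degree one let
$\chi_1=0$. The function $\chi_i$ commutes with $h_i$. We will repeatedly use the
following fact:
\begin{equation}\label{eq:support}
\text{for $j\ne i$, the support of $\chi_i$ in the variable $k_j$ has measure $\lesssim q^d$.}
\end{equation}
All times lie in $[0,\tau_*]$, and
$(\cG f)(\tau)=-\ci\int_0^\tau\rmd\tau'\,\rme^{-\ci(\tau-\tau')\Omega}f(\tau')$.

\subsection{A reference solution}

Let $\cL^\circ=\cL-\sum_i\chi_ih_i$. This operator preserves antisymmetry.

\begin{proposition}\label{prop:ref}
There are $n_0\ge3$, independent of $\lambda$, and a field $r^\circ(\tau)$ of
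degree at most $n_0$, with $r^\circ(0)=0$, such that
\begin{equation}\label{eq:ref}
\ci(r^\circ)'=\Omega r^\circ+\fs+\cL^\circ r^\circ+Q(r^\circ)+e,\qquad
\norm e\lesssim\lambda^{d+1},
\end{equation}
and
\begin{equation}\label{eq:refbounds}
|r^\circ|_\infty\prec1,\qquad
\norm{r^\circ}\lesssim|r^\circ|_1\prec\lambda^p,\qquad
\norm{\chi_3P_3(r^\circ-\cG\fs)}\prec\lambda^pq^{d/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $r^0=0$ and $r^{j+1}=\cG(\fs+\cL^\circ r^j+Q(r^j))$. We will take
$r^\circ=r^j$ for a fixed $j$. Pointwise $|\cG\fs|\prec|\Omega-\ci|^{-1}$, so
\eqref{eq:three} gives $|\cG\fs|_1\prec\lambda^p$. The operator $\cL^\circ$ is
bounded in $|\cdot|_1$ and $|\cdot|_\infty$, and $\cG$ costs at most a factor
$\tau_*$. By \eqref{eq:alg} and induction, the first two bounds in
\eqref{eq:refbounds} hold for every $r^j$.

We next bound the differences $d^j=r^{j+1}-r^j$ in the norm
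$\sup_\tau\norm{\cdot}$. With $T=\cG\cL^\circ$ we have $\norm T\prec1$ and
$\norm{d^{j+1}-Td^j}\prec\lambda^p\norm{d^j}$. Split $T=T_1+T_2+T_3$, where
\[
T_1=\cG\Bigl(\cL_++\sum_i(1-\chi_i)h_iP_{>1}\Bigr),\qquad
T_2=\cG\cL_-,\qquad T_3=\cG\cL_0P_1 .
\]
Lemmas \ref{lem:sublevel} and \ref{lem:GP}, with $B=\Omega$ and $y=1/\tau_*$,
give $\norm{T_1}\prec\lambda^{ap}$. Plancherel's theorem in time and
\eqref{eq:three} give
\begin{equation}\label{eq:LG}
\int_0^{\tau_*}\rmd\tau\,|\cL_-\cG f|^2
\prec\lambda^{4p}\int_0^{\tau_*}\rmd\tau\sum_{\mu'}\int\rmd b\,\rmd b'\,|f|^2 ,
\end{equation}
where $b,b'$ are the two integrated legs and all other legs are fixed. Hence
$\norm{T_2\cG}\prec\lambda^{2p}$.

The component $\mu$ of each iterate transforms like $\psi_\mu$ under the phase
rotations of the $m$ species, and we restrict $T$ to such fields. Their kernels
of degree one are supported on $\mu=\nu$. On these kernels $K=0$ and $\Omega=0$,
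and $\fb_0\fa_0\fb_0=0$ by \eqref{eq:ab}. Hence $T_3^2=0$. Every term of $T^3$
contains $T_1$, $T_2\cG$ or $T_3^2$, so $\norm{T^3}\prec\lambda^{ap}$. It follows
that $\norm{d^{j+3}}\prec\lambda^{ap}\norm{d^j}$. The error of $r^j$ in
\eqref{eq:ref} is $\lesssim\norm{d^{j-1}}$, and it is $\lesssim\lambda^{d+1}$ for
a large fixed $j$.

For the last bound in \eqref{eq:refbounds}, fix $b_1,b_2$ with $\chi_3=1$ and
write $r=r^{j-1}$. In degree three,
\[
r^j-\cG\fs=\cG\Bigl(\cL_+r+\sum_{i=1,2}(1-\chi_i)h_ir+Q(r)\Bigr)+\cG\cL_-r .
\]
The first two terms in the bracket have $L^2(\rmd b_3)$ norm $\lesssim|r|_1$. By
\eqref{eq:alg}, $|Q(r)|_2\prec|r|_1$, because at least one of two factors $r$
carries at most one fixed leg. Finally $r=\cG f$ with $|f|_\infty\prec1$, so
\eqref{eq:LG} gives $|\cG\cL_-r|_\infty\prec\lambda^{2p}$. Integration over
$b_1,b_2$, using \eqref{eq:support}, completes the proof.
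\end{proof}

\subsection{The growing part}

We now restore the removed terms at the linear level. In each degree let
\begin{equation}\label{eq:g}
\ci g_i'=(\Omega+h_i)g_i+f_i,\qquad g_i(0)=0,\qquad f_i=\chi_ih_ir^\circ .
\end{equation}
The kernels $g_i$ are signed permutations of each other, so $g=\sum_ig_i$ is a
field. Its degrees lie between $3$ and $n_0$, and $g_i=\chi_ig_i$. By
\eqref{eq:support}, \eqref{eq:refbounds} and Lemma \ref{lem:twobody}(a),
\begin{equation}\label{eq:gup}
\norm{f_i}\lesssim\eps,\qquad\norm{g_i(\tau)}\lesssim\eps\rme^{\gamma_+\tau}.
\end{equation}

\begin{proposition}\label{prop:g}
Let $0<\delta<1$. There is $\tau_1\le\tau_*$ such that, with
$\theta=\theta(\tau)=\rme^{\tau-\tau_1}$,
\begin{equation}\label{eq:envelope}
\eps+\sum_i\norm{g_i(\tau)}\lesssim\delta\theta^{\gamma_-},\qquad0\le\tau\le\tau_1 .
\end{equation}
If $\gamma=0$, one can take $\tau_1=\tau_*$. If $\gamma>0$, one can arrange that
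\begin{equation}\label{eq:tau1}
\frac{d/2-ad}{\gamma+\eta}\le\liminf_{\lambda\to0}\frac{\tau_1}\ell
\le\limsup_{\lambda\to0}\frac{\tau_1}\ell\le\frac d{2\gamma},
\end{equation}
and that $\norm{h_1g_1(\tau_2)}\gtrsim\delta$ for some $\tau_2\le\tau_1$.
\end{proposition}

\begin{proof}
For $\gamma=0$ the claim follows from \eqref{eq:gup} and \eqref{eq:param}. Let
$\gamma>0$, and let $\Pi_i$ act as $\Pi_{K_i}$. Define
\[
\tilde g_i(\tau)=-\ci\int_0^{\tau_*}\rmd\tau'\,
\rme^{-\ci(\tau-\tau')(\Omega+h_i)}\Pi_if_i(\tau'),\qquad
Z(\tau)=\sum_i\norm{\tilde g_i(\tau)} .
\]
Lemma \ref{lem:twobody}(b) gives
\begin{equation}\label{eq:Z}
\norm{g_i-\tilde g_i}\lesssim\eps\rme^{(\gamma-3\eta)\tau},\qquad
Z(\tau)\lesssim\rme^{-\gamma_-(\tau'-\tau)}Z(\tau')\quad\text{for }\tau\le\tau' .
\end{equation}
In particular $Z\lesssim\eps\rme^{\gamma_+\tau}$, which is $o(1)$ for
$\tau\le\tau_*/4$.

Let $Y$ be as in Lemma \ref{lem:twobody}(c). The kernel $\chi_3(Y-\cG\fs)$ solves
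the degree three part of \eqref{eq:g} for $i=3$, with $r^\circ$ replaced by
$\cG\fs$. By \eqref{eq:refbounds} it differs from $P_3g_3$ by
$O(\lambda^p\eps\rme^{\gamma_+\tau})$. Also $\norm{\chi_3\cG\fs}\lesssim\eps$.
For $0<\eta'\le\eta$ and $\tau_*/4\le\tau\le\tau_*$ we obtain
\begin{equation}\label{eq:Zlow}
Z(\tau)\ge c\lambda^{d/2}\rme^{(\gamma-\eta')\tau}
-C\eps\bigl(\lambda^p\rme^{\gamma_+\tau}+\rme^{(\gamma-3\eta)\tau}\bigr)
\ge\frac c2\lambda^{d/2}\rme^{(\gamma-\eta')\tau}.
\end{equation}
The last step uses that $\lambda^{p-ad}\rme^{2\eta\tau_*}$ and
$\lambda^{-ad}\rme^{-\eta\tau_*/2}$ tend to zero, by \eqref{eq:param}. Thus
$Z(\tau_*)\to\infty$.

Let $\tau_1$ be the first time at which $Z=\delta$. Then
$\tau_*/4<\tau_1<\tau_*$. The upper bound on $Z$ and \eqref{eq:Zlow}, in which
$\eta'$ is arbitrary, give \eqref{eq:tau1}. By \eqref{eq:Zlow} with $\eta'=\eta$
we also have $\eps\rme^{(\gamma-3\eta)\tau_1}=o(\delta)$. Together with
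\eqref{eq:Z}, this proves \eqref{eq:envelope} and
$\sum_i\norm{g_i(\tau_1)}\ge\delta/2$.

By \eqref{eq:envelope} there is $R$, independent of $\delta$ and $\lambda$, such
that $\sum_i\norm{g_i(\tau_1-R)}\le\delta/4$. Since $\Omega$ is self-adjoint,
\eqref{eq:g} implies
\[
\frac\delta4\le\sum_i\int_{\tau_1-R}^{\tau_1}\rmd\tau\,
\bigl(\norm{h_ig_i}+\norm{f_i}\bigr).
\]
The terms $f_i$ contribute $o(\delta)$. In each degree, $\norm{h_ig_i}$ does not
depend on $i$. This gives the time $\tau_2$.
\end{proof}

\section{Comparison with the exact evolution}\label{sec:exact}

By Lemma \ref{lem:product}, there is a constant $C_{\rm L}$, depending only on
$V$ and $W$, with the following property. If $r$ has degree at most $D$,
$\norm r\le1$ and $u=\psi+r$, then
\begin{equation}\label{eq:Lip}
\norm{\cN(\Psi)-\cN(u)-\Sigma(\bk)(\Psi-u)}
\le C_{\rm L}\norm{\Psi-u}+C_{D,N}\norm r^N .
\end{equation}
We fix the remaining parameters in this order. First choose an integer $N\ge2$
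with $N\eta>C_{\rm L}$. Then put $n_{j+1}=3n_j+2$, starting from $n_0$, and let
$D=n_{N+1}$. The amplitude $\delta$ is chosen last. Let $r$ solve the truncation
of \eqref{eq:r},
\begin{equation}\label{eq:trunc}
\ci r'=P_{\le D}\bigl(\Omega r+\fs+\cL r+Q(r)\bigr),\qquad r(0)=0 .
\end{equation}
By \eqref{eq:alg}, the solution exists for as long as it stays bounded.

\begin{proposition}\label{prop:trunc}
If $\delta$ is small enough, then $r$ exists on $[0,\tau_1]$, and there
\[
\norm{r-r^\circ-g}\lesssim\delta^2\theta^{\gamma+2\eta},\qquad
\norm r\lesssim\delta\theta^\eta,\qquad
\norm{P_{>n_j}r}\lesssim\delta^2\theta^{\gamma+(j+2)\eta}\quad(0\le j\le N).
\]
\end{proposition}

\begin{proof}
Let $B$ be the operator of Lemma \ref{lem:many} for $P=P_{\le D}$. By
\eqref{eq:ref} and \eqref{eq:g}, the field $v=r-r^\circ-g$ satisfies $v(0)=0$ and
\[
\ci v'=Bv+\cL_+g+\cL_-g+\sum_{i\ne j}h_jg_i+P\bigl(Q(r)-Q(r^\circ)\bigr)-e .
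\]
Both $\cL_-$ and $h_j$, $j\ne i$, integrate $g_i$ over some leg other than $i$. By
\eqref{eq:support} and the Cauchy--Schwarz inequality, the third and fourth terms
on the right are
$\lesssim q^{d/2}\sum_i\norm{g_i}\lesssim\lambda^p\delta\theta^{\gamma_-}$. The
error $e$ obeys the same bound, because $\lambda^{d+1}\le\lambda^p\eps$. As long
as $\norm v\le\delta\theta^{\gamma_-}$, we have
\[
\norm{Q(r)-Q(r^\circ)}
\lesssim(\ell^C\lambda^p+\delta\theta^{\gamma_-})\,\delta\theta^{\gamma_-}.
\]
We treat $\cL_+g$ by Lemma \ref{lem:GP} with $\vartheta\lesssim\lambda^{2p}$, and
the other terms by the semigroup bound of Lemma \ref{lem:many}. Since
$2\gamma_->\gamma_+$ and $0\le\gamma_+-\gamma_-\le5\eta$, this gives
\[
\norm{v(\tau)}\lesssim\delta^2\theta^{2\gamma_-}
+\ell^C\lambda^p\rme^{5\eta\tau}\delta\theta^{\gamma_-}
\lesssim\bigl(\delta^2+\ell^C\lambda^p\rme^{6\eta\tau_*}\bigr)\theta^{\gamma+2\eta}
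\lesssim\delta^2\theta^{\gamma+2\eta}.
\]
For small $\delta$ this improves the assumed bound on $v$, so it holds on all of
$[0,\tau_1]$. The bound on $\norm r$ follows, because
$\theta^\eta\ge\lambda^{p/20}$.

The last claim holds for $j=0$, since $P_{>n_0}r=P_{>n_0}v$. Assume it for $j$,
and now let $P$ project onto the degrees in $(n_{j+1},D]$. Then
\[
\ci(Pr)'=P(\Omega+\cL)Pr+P\cL_+P_{\le n_{j+1}}P_{>n_j}r+PQ(r).
\]
Each term of $PQ(r)$ contains a factor of degree above $n_j$, so
$\norm{PQ(r)}\lesssim\norm r\norm{P_{>n_j}r}$. As $\gamma+(j+2)\eta>\gamma_+$,
Lemmas \ref{lem:GP} and \ref{lem:many} give
\[
\norm{Pr}\lesssim(\lambda^p+\theta^\eta)\,\delta^2\theta^{\gamma+(j+2)\eta}.
\]
Since $\lambda^p\le\theta^\eta$, the induction is complete.
\end{proof}

\begin{proposition}\label{prop:exact}
If $\delta$ is small enough, then the exact field satisfies on $[0,\tau_1]$
\[
\norm{\Psi-\psi-r}\lesssim\delta^2\theta^{N\eta},\qquad
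\norm{\Psi-\psi}\lesssim\delta\theta^\eta,\qquad
\norm{\Psi-\psi-g}\lesssim\delta^2 .
\]
\end{proposition}

\begin{proof}
The field $u=\psi+r$ satisfies \eqref{eq:Psi} up to the error
$P_{>D}(\cL r+Q(r))$, whose norm is
$\lesssim\norm{P_{>n_N}r}\lesssim\delta^2\theta^{N\eta}$. Also
$\norm r^N\lesssim\delta^2\theta^{N\eta}$. The group $\rme^{-\ci\tau\Omega}$ is
unitary on all fields, so Duhamel's formula and \eqref{eq:Lip} give
\[
\norm{(\Psi-u)(\tau)}\le\int_0^\tau\rmd\tau'\,
\bigl(C_{\rm L}\norm{(\Psi-u)(\tau')}+C\delta^2\theta(\tau')^{N\eta}\bigr).
\]
Since $N\eta>C_{\rm L}$, Gr\"onwall's inequality proves the first bound. The other
two follow from Propositions \ref{prop:trunc} and \ref{prop:ref}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of the breakdown result}

We return to the finite lattice by Lemma \ref{lem:volume} of the Appendix. It
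applies because $\tau_*/\lambda\le\lambda^{-3/2}\le L^{3/4}$.

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
If $\gamma>0$, take $\eta$ and $a$ so small that the left hand side of
\eqref{eq:tau1} exceeds $M$. Fix a small $\delta$. Whether or not $\gamma=0$, we
then have $\tau_1-M\ell\gtrsim\ell$. By Proposition \ref{prop:exact}, there is
$\beta>0$ such that $\norm{\Psi-\psi}\lesssim\lambda^\beta$ for $\tau\le M\ell$.
The two-point function $\E[a_s^*(0,t)a_s(x,t)]$ is the scalar product in $\fF$ of
$\Psi_{s,+}$ and its translate by $x$. It therefore differs from its initial
value by $O(\lambda^\beta)$, uniformly in $x$. By Lemma \ref{lem:volume}, the
same holds on $\Lambda$ for $|x|_\infty\le L/8$. The Fourier coefficients of
$\varphi$ decay rapidly, so the remaining $x$ contribute $O(\lambda^\beta)$ as
well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $t_\lambda=\tau_2/\lambda$. All fields are evaluated at $\tau_2$. We first
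find a local observable with correlations at large distances.

The function $\fa_K\Gamma$ is a combination, with bounded coefficients, of
finitely many Fourier coefficients of $\Gamma$. Since
$\norm{h_1g_1}\gtrsim\delta$, there are $\mu,\nu$, a point $y$ in a fixed finite
set, and a degree $3\le n\le n_0$, such that the function
\[
G(b_2,\dots,b_n)=\int\rmd k\,\rme^{-2\pi\ci k\cdot y}\,(\fb_{K_1}P_ng_1)(\mu,\nu,k)
\]
has norm $\gtrsim\delta$. Consider the commutator
\begin{equation}\label{eq:O}
O=\tfrac12[\psi_{\bar\nu}(y),\psi_\mu(0)],
\end{equation}
and let $O[u]$ be the same expression in a field $u$. By Lemma \ref{lem:product}
and Proposition \ref{prop:exact}, $\norm{O[\Psi]-O[\psi+g]}\lesssim\delta^2$.

Apply the projection $\ind(\dist(\bk,\cK)\le q)P_{n-1}$ to $O[\psi+g]$. The term
quadratic in $g$ has norm $\lesssim\delta^2$. In the term $O[\psi]$, and in the
linear terms without a contraction, the projection confines the leg of a factor
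$\psi$ to a set of measure $\lesssim q^d$. These terms thus have norm
$\lesssim q^{d/2}$. By \eqref{eq:Gamma}, the kernel of the linear terms with a
contraction is $n$ times the expression defining $G$, with $g$ in place of $g_1$.
The parts $g_i$, $i\ne1$, contribute $\lesssim q^{d/2}$ by \eqref{eq:support}.
The function $G$ itself is unchanged by the projection, because
$g_1=\chi_1g_1$. Hence
\[
\norm{\ind(\dist(\bk,\cK)\le q)\,P_{>0}\,O[\Psi]}\ge c\delta-C\delta^2-o(1).
\]
We now fix $\delta$ so small that $c\delta>2C\delta^2$. After replacing $O$ by its
real or imaginary part, we find $K_0\in\cK$ and $c_1>0$, with $c_1$ independent of
$\lambda$, such that
\[
\norm{\ind(|\bk-K_0|\le q)\,(O[\Psi]-\E\,O[\Psi])}\ge c_1 .
\]

For an integer $R$, define the cube average
\begin{equation}\label{eq:OR}
O_R=R^{-d}\sum_{x\in\{1,\dots,R\}^d}\rme^{-2\pi\ci K_0\cdot x}\,O(x).
\end{equation}
It is self-adjoint, since $2K_0=0$. On $\fF$, this averaging is multiplication by
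$R^{-d}\sum_x\rme^{2\pi\ci(\bk-K_0)\cdot x}$. For fixed $R$ and small $\lambda$,
this function has modulus at least $\frac12$ when $|\bk-K_0|\le q$. The variance
of $O_R$ at time $t_\lambda$ is therefore at least $c_1^2/4$. By Lemma
\ref{lem:volume}, it is at least $c_1^2/8$ on $\Lambda$.

The von Neumann entropy is conserved, and it equals $|\Lambda|S_L[W]$. Lemma
\ref{lem:entropy} thus gives
\[
S_L[W^{\lambda,L}_{t_\lambda}]-S_L[W]\ge c_2(c_1^2/8)^2-R^{-d}\ln2 .
\]
The constants $c_1,c_2$ do not depend on $R$. Taking $R$ large proves the second
inequality in \eqref{eq:main}. The first is the concavity of $S_L$. Finally,
$\limsup\lambda t_\lambda/\ell\le d/(2\gamma)$ by \eqref{eq:tau1}, while
\eqref{eq:main} and part (b) force $\liminf\lambda t_\lambda/\ell\ge d/(2\gamma)$.
\end{proof}

\subsection{Proof of the result on unstable data}

\begin{proof}[Proof of Theorem \ref{thm:data}]
The operators of Definition \ref{def:gamma} depend continuously on $W$ in norm.
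Isolated eigenvalues persist under small perturbations, which proves openness.

(a) Let $m=1$, $F=1-W-W^\pi$ and $E=\Sigma+\Sigma^\pi$. The functions $F$, $E$ and
$\nabla\omega$ are invariant under the reflection $k\mapsto K_\pi-k$. Put
\[
\mathcal V(k,k')=\FT V(k-k')-\FT V(k+k'-K_\pi).
\]
This kernel is symmetric, and it is odd under the reflection in each variable. If
$\phi^\pi=-\phi$, then $\FT V*\phi=\frac12\int\rmd k'\,\mathcal V(\cdot,k')\phi(k')$.
Thus a nonreal $z$ is an eigenvalue of $A^{\rm pp}(\xi)$ if and only if
\begin{equation}\label{eq:BS}
u=\frac12\int\rmd k'\,
\frac{\mathcal V(\cdot,k')F(k')u(k')}{z-\xi\cdot\nabla\omega(k')-E(k')}
\end{equation}
has a nonzero solution $u$ in the range of $\mathcal V$, which has finite
dimension.

Since $V\ne0$ and $V(0)=0$, the trigonometric polynomial $\mathcal V$ is not zero.
So there are points $k^1,k^2$ with $\mathcal V(k^1,k^2)\ne0$ and
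$\nabla\omega(k^1)\ne\nabla\omega(k^2)$. Let $0\le\chi\le\frac14$ be a smooth
bump at the origin, with integral $\kappa>0$, and take
\[
W(k)=\tfrac12-\chi(k-k^1)+\chi(k-k^2).
\]
Let the support of $\chi$ shrink to a point. Then $F/\kappa$ converges weakly to
$\delta_{k^1}-\delta_{k^2}$ plus its reflection, and $E/\kappa$ converges
uniformly to a real function $E_0$. Put $\xi=\kappa\xi'$ and $z=\kappa\zeta$.
Locally uniformly in $\im\zeta>0$, equation \eqref{eq:BS} converges to
\[
u=\frac{\mathcal V(\cdot,k^1)u(k^1)}{\zeta-D_1}
-\frac{\mathcal V(\cdot,k^2)u(k^2)}{\zeta-D_2},\qquad
D_j=\xi'\cdot\nabla\omega(k^j)+E_0(k^j).
\]
With $\mathcal V_{ij}=\mathcal V(k^i,k^j)$, this has a nonzero solution exactly
when $\zeta$ is an eigenvalue of
\[
\begin{pmatrix}D_1+\mathcal V_{11}&\mathcal V_{12}\\
-\mathcal V_{12}&D_2-\mathcal V_{22}\end{pmatrix}.
\]
Choose $\xi'$ so that the diagonal entries agree. The eigenvalues then have
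imaginary parts $\pm\mathcal V_{12}\ne0$. Hurwitz's theorem, applied to the
determinant of \eqref{eq:BS}, shows that $\gamma>0$ if the bump is narrow enough.

In the explicit example we may assume $vf\ne0$. Write $y=\sin(2\pi k_1)$, so that
$F=2fy$ and $E=2vfy$. Choose $\xi$ along the first axis so that
$\xi\cdot\nabla\omega+E=-vfy$. A function $\phi=\cos(2\pi k_2)\phi_1(y)$ satisfies
$\phi^\pi=-\phi$ and $\FT V*\phi=v\cos(2\pi k_2)\int\rmd k_1\,\phi_1(y)$. Hence
$z=\ci\rho$, $\rho>0$, is an eigenvalue if
\[
1=\int_0^1\rmd k_1\,\frac{2vfy}{\ci\rho+vfy}
=2\Bigl(1-\frac{\rho}{\sqrt{\rho^2+v^2f^2}}\Bigr).
\]
The solution is $\rho=|vf|/\sqrt3$.

(b) In the Hubbard model each $\Sigma_s$ is constant, and the operators with
$s=s'$ are self-adjoint. Up to a real constant, the others are
$\phi\mapsto\xi\cdot\nabla\omega\,\phi+UF\int\phi$. Here $F$ is one of the two
functions in the statement, up to a sign or a reflection, neither of which
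affects crossings. For $\xi=0$ the spectrum is real. For $\xi=\kappa e$ with real
$\kappa\ne0$, a nonreal number $\kappa\zeta$ is an eigenvalue if and only if
\[
\Phi_e(\zeta)\coloneqq\int\rmd k\,\frac{F(k)}{\zeta-e\cdot\nabla\omega(k)}=\frac\kappa U .
\]
So $\gamma>0$ if and only if some $\Phi_e$ takes a nonzero real value in the upper
half-plane. There $-\pi^{-1}\im\Phi_e$ is the Poisson integral of the image
measure. If this measure has one sign, then either $\Phi_e=0$ or $\im\Phi_e$ never
vanishes. If it takes both signs, so does $\im\Phi_e$. The range of $\Phi_e$ is
then open and connected and meets both half-planes, so it contains a nonzero real
number.

Finally, $F$ has a crossing whenever $\int F=0$ and $\int F\,\nabla\omega\ne0$.
Since $(\nabla\omega)^\pi=\nabla\omega$, this gives the two special cases.
\end{proof}

\subsection{Proof of the lower bound for the truncation error}

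\begin{proof}[Proof of Corollary \ref{cor:error}]
Put $T_\lambda=\lambda^2t_\lambda=O(\lambda\ell)$. The first claim follows by
comparing the times $0$ and $T_\lambda$, using \eqref{eq:main} and the smooth test
functions $\ln((1-W_s)/W_s)$.

For the second claim, consider $\Delta\omega$ as a random variable, with
$k_0,k_1,k_2$ uniform on $\T^d$. Its characteristic function is
$u\mapsto(\int_0^1\rmd K\,J_0(2u\cos\pi K)^2)^d$, where $J_0$ is the Bessel
function. This is integrable for $d\ge3$, so $\Delta\omega$ has a bounded density.
As $\omega$ is Lipschitz, the fraction of points of $(\Lambda^*)^3$ with
$|\Delta\omega|\le u$ is $\lesssim u+L^{-1}$. For $L\ge\lambda^{-2}$ we get
\[
\int_{(\Lambda^*)^3}\rmd k_0\rmd k_1\rmd k_2\,\min(\lambda^{-2},|\Delta\omega|^{-1})
\lesssim\ell .
\]
By \eqref{eq:kin} and the uniform bound on $W^{\rm kin}$, it follows that
$\int_{\Lambda^*}|W^{\rm kin}_{T_\lambda}-W|\lesssim T_\lambda\ell\to0$. On the
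other hand, $\int_{\Lambda^*}|W^{\lambda,L}_{t_\lambda}-W|\gtrsim1$ by
\eqref{eq:main}.
\end{proof}

\appendix
\section{Appendix}

\subsection{Finite and infinite lattices}

\begin{lemma}\label{lem:volume}
Let $X\in\fA$ be even and supported in $\{|x|_\infty\le L/8\}$, with
$\norm X_{\rm op}\le1$. Let $\lambda\le1$ and $|t|\le L^{3/4}$. For every $N$, the
expectations of $X$ at time $t$ on $\Lambda$ and on $\Z^d$ differ by at most
$C_NL^{-N}$.
\end{lemma}

\begin{proof}
We use the Lieb--Robinson bound for bounded even interactions of finite range
\cite{NSY}. It implies that changing the Hamiltonian at distance at least $R$ from
$\supp X$ changes $X(t)$ by at most $C|\supp X|\,\rme^{C|t|-cR}$ in operator norm.
Up to an error $C\rme^{-cL}$, both evolutions may therefore be replaced by the
evolution in the box $\{|x|_\infty\le L/4\}$.

The restrictions of the two initial states to this box are quasi-free. Their
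covariance matrices $\mathsf C$ have spectra in a fixed compact subset of $(0,1)$.
By Poisson summation and smoothness of $W$, these matrices differ by less than any
power of $L^{-1}$. The restricted states are Gibbs states of the quadratic
Hamiltonians with matrices $\ln(\mathsf C^{-1}-1)$. So these Hamiltonians, and
hence the states, also differ in norm by less than any power of $L^{-1}$.
\end{proof}

\subsection{Correlations and entropy}

\begin{lemma}\label{lem:entropy}
Let $\rho$ be a strictly positive density matrix on $\Lambda$, invariant under
translations and under the phase rotations of each species. Let $\widetilde W$ be
its momentum distribution. Let $O$ be the real or imaginary part of \eqref{eq:O},
and define $O_R$ by \eqref{eq:OR}, where $2|y|_\infty<R\le L/2$. Then
\[
S_L[\widetilde W]+|\Lambda|^{-1}\tr\rho\ln\rho
\ge c_2\Var_\rho(O_R)^2-R^{-d}\ln2 ,
\]
with $c_2>0$ independent of $\rho$, $R$ and $L$.
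\end{lemma}

\begin{proof}
Let $\tilde\rho$ be the quasi-free state with distribution $\widetilde W$. It
agrees with $\rho$ on quadratic operators, and $\ln\tilde\rho$ is quadratic. Hence
the left hand side equals $|\Lambda|^{-1}S(\rho|\tilde\rho)$, where
$S(\cdot|\cdot)$ is the relative entropy.

Let $X_1,\dots,X_n$, with $n=\lfloor L/(2R)\rfloor^d$, be translates of
$O_R-\tr\rho O_R$ with disjoint supports. They are even, so they commute. The Gibbs
variational principle and the Golden--Thompson inequality give, for $u>0$,
\[
uR^d\sum_j\tr\rho|X_j|
\le S(\rho|\tilde\rho)+\ln\tr\tilde\rho\,\rme^{uR^d\sum_j|X_j|}
\le S(\rho|\tilde\rho)+n\ln2+\max_Y\,\ln\tr\tilde\rho\,\rme^{uY}.
\]
The maximum is over the $2^n$ operators $Y=R^d\sum_j\pm X_j$. Each $Y$ has mean
zero in $\tilde\rho$. Up to a constant, it is quadratic in the fields, with
coefficients whose squared moduli sum to at most $C|\Lambda|$.

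The second derivative of $\ln\tr\tilde\rho\,\rme^{uY}$ in $u$ is the variance of
$Y$ in the state proportional to $\rme^{uY/2}\tilde\rho\,\rme^{uY/2}$. This state
is quasi-free, and its two-point matrix has norm at most one. By Wick's theorem,
the variance is at most $C|\Lambda|$. Thus
$\ln\tr\tilde\rho\,\rme^{uY}\le Cu^2|\Lambda|$. Moreover, $|X_j|\ge X_j^2/2$ and
$4^{-d}|\Lambda|\le nR^d\le|\Lambda|$. We conclude that
\[
|\Lambda|^{-1}S(\rho|\tilde\rho)\ge\tfrac12\,4^{-d}u\Var_\rho(O_R)-Cu^2-R^{-d}\ln2 ,
\]
and optimizing over $u$ proves the claim.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BCEP} D.~Benedetto, F.~Castella, R.~Esposito, and M.~Pulvirenti.
On the weak-coupling limit for bosons and fermions.
\emph{Math. Models Methods Appl. Sci.} 15 (2005).

\bibitem{BR} O.~Bratteli and D.~W. Robinson.
\emph{Operator Algebras and Quantum Statistical Mechanics 2}.
Springer, second edition, 1997.

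\bibitem{Cas} B.~Castaing. Polarized $^3$He. \emph{Physica B} 126 (1984).

\bibitem{DH1} Y.~Deng and Z.~Hani. Full derivation of the wave kinetic equation.
\emph{Invent. Math.} 233 (2023).

\bibitem{DH2} Y.~Deng and Z.~Hani. Long time justification of wave turbulence
theory. arXiv:2311.10082.

\bibitem{ESY} L.~Erd\H{o}s, M.~Salmhofer, and H.-T. Yau.
On the quantum Boltzmann equation. \emph{J. Stat. Phys.} 116 (2004).

\bibitem{FLMS} M.~L.~R. F\"urst, J.~Lukkarinen, P.~Mei, and H.~Spohn.
Derivation of a matrix-valued Boltzmann equation for the Hubbard model.
\emph{J. Phys. A} 46 (2013). arXiv:1306.0934.

\bibitem{Gre} E.~Grenier. On the nonlinear instability of Euler and Prandtl
equations. \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{GS} Y.~Guo and W.~A. Strauss. Nonlinear instability of double-humped
equilibria. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 12 (1995).

\bibitem{HKN} D.~Han-Kwan and T.~T. Nguyen. Instabilities in the mean field
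limit. \emph{J. Stat. Phys.} 162 (2016).

\bibitem{HL} N.~T. Ho and L.~J. Landau. Fermi gas on a lattice in the van Hove
limit. \emph{J. Stat. Phys.} 87 (1997).

\bibitem{Hug} N.~M. Hugenholtz. Derivation of the Boltzmann equation for a Fermi
gas. \emph{J. Stat. Phys.} 32 (1983).

\bibitem{LMS} J.~Lukkarinen, P.~Mei, and H.~Spohn. Global well-posedness of the
spatially homogeneous Hubbard--Boltzmann equation.
\emph{Comm. Pure Appl. Math.} 68 (2015). arXiv:1212.2575.

\bibitem{LP} J.~Lukkarinen and S.~Pirnes. Symmetric and antisymmetric cumulant
hierarchies and Wick polynomials of operators. arXiv:2610.31374.

\bibitem{LPV} J.~Lukkarinen, S.~Pirnes, and A.~Vuoksenmaa. Finite lattice kinetic
equations for bosons, fermions, and discrete NLS. arXiv:2601.10486.

\bibitem{LS09} J.~Lukkarinen and H.~Spohn. Not to normal order -- notes on the
kinetic limit for weakly interacting quantum fluids.
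\emph{J. Stat. Phys.} 134 (2009). arXiv:0807.5072.

\bibitem{LS11} J.~Lukkarinen and H.~Spohn. Weakly nonlinear Schr\"odinger
equation with random initial data. \emph{Invent. Math.} 183 (2011).

\bibitem{MNST} P.~S. Madsen, P.~T. Nam, H.~Spohn, and M.-B. Tran. On the
asymptotic behavior at the kinetic time of a weakly interacting Fermi gas.
arXiv:2605.13499.

\bibitem{Mor} T.~Morinaga. Fast neutrino flavor instability and neutrino flavor
lepton number crossings. \emph{Phys. Rev. D} 105 (2022). arXiv:2103.15267.

\bibitem{NSY} B.~Nachtergaele, R.~Sims, and A.~Young. Lieb--Robinson bounds, the
spectral flow, and stability of the spectral gap for lattice fermion systems.
\emph{Contemp. Math.} 717 (2018).

\bibitem{Pen} O.~Penrose. Electrostatic instabilities of a uniform non-Maxwellian
plasma. \emph{Phys. Fluids} 3 (1960).

\bibitem{Yang} C.~N. Yang. $\eta$ pairing and off-diagonal long-range order in a
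Hubbard model. \emph{Phys. Rev. Lett.} 63 (1989).

\end{thebibliography}

\end{document}
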